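# On blowup formulae for the $S$-duality conjecture of Vafa and Witten: smooth four-manifolds

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

One of the predictions which Vafa and Witten [V-W] drew from $S$-duality concerns blowups. When a smooth four-manifold $X$ is replaced by $\widetilde X=X\#\overline{\mathbb{CP}}{}^2$, the generating function for the Euler characteristics of instanton moduli spaces should be multiplied by a function independent of $X$. Li and Qin [L-Q1, L-Q2] proved this in rank two for algebraic surfaces with $(H\cdot c_1)$ odd. They refined it to virtual Hodge polynomials and computed the universal functions. For Gieseker spaces their factor is
$$q^{\frac1{12}}\widetilde{\widetilde Z}_a(x,y,q)=\frac{\sum_{n\in\mathbb Z}(xy)^{\frac{(2n+a)^2-(2n+a)}2}q^{\frac{(2n+a)^2}4}}{\prod_{n\ge1}(1-(xy)^{2n}q^n)^2}.\tag{1.1}$$
For Uhlenbeck spaces their factor at $x=y=1$ is $\sum_nq^{(n+a/2)^2}/(1-q)$.

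Arbitrary rank was treated by Yoshioka [Yos], Göttsche [Got] and Nakajima–Yoshioka [N-Y]. Baranovsky [Bar] deduced a formula for the intersection cohomology of Uhlenbeck spaces. Other structure groups were studied in [Kap], and virtual invariants in [K-L-T, A-K-L]. All of this work concerns algebraic surfaces. Here we prove the formula for smooth four-manifolds with regular moduli spaces, in every rank and at the level of Betti numbers. We know of no earlier proof in the smooth setting, even for Euler characteristics in rank two.

We first fix notation. Let $(X,g)$ be a closed connected oriented Riemannian four-manifold, let $L$ be a Hermitian line bundle with $c_1(L)=c$, and let $r\ge2$. Bundles are Hermitian of rank $r$ with determinant $L$, and have *charge* $\kappa=c_2-\frac{r-1}{2r}c^2$. Connections are $PU(r)$-connections, gauge transformations have determinant one, and $\mathfrak g$ is the adjoint bundle. Let $M_\kappa(X)$ be the moduli space of instantons, that is, of anti-self-dual connections, and let
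$$\overline M_\kappa(X)=\coprod_{n\ge0}M_{\kappa-n}(X)\times\operatorname{Sym}^n(X)$$
carry the Uhlenbeck topology [D-K, §4.4]. An instanton $A$ is *good* if it is irreducible and $d_A^+$ is onto.

We stratify $\overline M_\kappa$ by the partition $\nu$ formed by the multiplicities of the cycle. If all instantons are good, the stratum of $\nu$ has codimension $4r|\nu|-4\ell(\nu)$. Let $IC$ be Deligne's middle perversity complex for this stratification, equal to $\mathbb Q$ in degree zero on $M_\kappa$. Its cohomology is $IH^*$, and $IP(\,\cdot\,;y)=\sum_i\dim IH^i\,y^i$.

Choose $x_0\in X$ and oriented coordinates $z\in\mathbb C^2$ centred there, with $g=g_{\rm eu}+O(|z|^2)$. Let $\widetilde X$ be the blowup in these coordinates and $E$ the exceptional curve. On $\widetilde X$ we use the determinant $L(-aE)$, where $0\le a<r$. Fix a cut-off function $\beta$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For small $\lambda>0$, let $g^K_\lambda$ be the Kähler metric with potential $|z|^2+\lambda^2\beta(|z|/\sqrt\lambda)\log(|z|^2/\lambda)$, and put
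$$g_\lambda=g^K_\lambda+\bigl(1-\beta(|z|/\sqrt\lambda)\bigr)(g-g_{\rm eu}).\tag{1.2}$$
This is $g$ for $|z|\ge2\sqrt\lambda$. For $|z|\le\sqrt\lambda$ it is the Burns metric, which is conformal to the Fubini–Study metric. Moduli spaces on $\widetilde X$ are taken for $g_\lambda$ with $\lambda$ small, depending on the charge. This corresponds to the polarization $H_\infty$ of [L-Q2]. Finally, put
$$\Theta_a(y,q)=\sum_{\substack{k\in\mathbb Z^r\\ k_1+\dots+k_r=a}}\ \prod_{i<j}y^{(k_i-k_j)(k_i-k_j-1)}q^{\frac{(k_i-k_j)^2}{2r}}.$$

We prove the following two formulae.

**Theorem 1.3.** *Assume that all instantons on $(X,g)$ are good. Then the intersection cohomology groups below are finite-dimensional, and*
$$\sum_\kappa IP(\overline M_\kappa(\widetilde X);y)\,q^\kappa=\frac{\Theta_a(y,q)}{\prod_{n\ge1}(1-y^{2rn}q^n)^{r-1}}\cdot\sum_\kappa IP(\overline M_\kappa(X);y)\,q^\kappa .$$

**Theorem 1.4.** *Under the same assumption, the Euler characteristics below are defined, and*
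$$\sum_\kappa\chi(\overline M_\kappa(\widetilde X))\,q^\kappa=\frac{\Theta_a(1,q)}{1-q}\cdot\sum_\kappa\chi(\overline M_\kappa(X))\,q^\kappa .$$

Suppose that $r=2$, that $X$ is simply connected with $b^+>0$, and that $c\not\equiv0\pmod2$. Then there are no flat connections, and for a generic metric all instantons are good [F-U], [D-K, §4.3].

**Corollary 1.5.** *In rank two, both formulae hold for every simply connected smooth four-manifold with $b^+>0$, every $c\not\equiv0\pmod 2$, and a generic metric.*

For $r=2$, the factor in Theorem 1.4 is that of Li and Qin. To compare Theorem 1.3 with (1.1), form the series
$$\prod_{n\ge1}\prod_{i=0}^4\bigl(1-(-y)^{2rn+i-2}q^n\bigr)^{(-1)^{i+1}b_i(X)}\cdot\sum_\kappa IP(\overline M_\kappa(X);y)\,q^\kappa.\tag{1.6}$$
On an algebraic surface with $K_X\cdot H<0$ and $\gcd(r,c\cdot H)=1$, this is the Poincaré series of the Gieseker spaces [Bar, Theorem 3.7]. By Theorem 1.3, in rank two its blowup factor is exactly $q^{1/12}\widetilde{\widetilde Z}_a(y,y,q)$, whether or not $X$ is algebraic.

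Section two contains an isotopy lemma for ideal instantons. In section three we use it to move bubbles, together with the exceptional curve, from one four-manifold to another. Section four describes the algebraic model $\mathbb P^2$. In section five we transport the decomposition theorem from this model to $X$ and find the universal functions. We also show there that the formulae fail if reducible instantons are allowed.

Several ideas come from elsewhere. Estimates that are uniform under bubbling go back to Taubes [Tau], and continuity of gluing maps at lower strata was studied by Feehan and Leness [F-L]. The rotation in section three is the one used to prove excision for the index. It is also familiar as the gluing and anti-gluing of Hofer, Wysocki and Zehnder. Buchdahl [Buc] studied shrinking exceptional curves on complex surfaces. Reading off a universal function from one rational surface is the method of [L-Q2].

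## 2. An isotopy lemma for ideal instantons

The aim of this section is to carry ideal solutions homeomorphically along a path of regular equations, uniformly down to $\lambda=0$. As in Thom's isotopy lemma, we integrate a vector field on each stratum and then prove that the flows fit together.

Let $W$ be a closed oriented four-manifold, possibly disconnected, with a line bundle, a point $x_0$ and a chart $z$. Let $g_t$, $0\le t\le1$, be a smooth path of metrics of the form $g_{\rm eu}+O(|z|^2)$ at $x_0$. For $0<\lambda\le\lambda_0$, let $W_\lambda$ be the blowup with the metric $g_{t,\lambda}$ given by (1.2). Put $W_0=(W,g_t)$. Let $\delta\in[0,1)$ be the fractional part of $(r-1)a^2/2r$.

Fix a charge on each component of $W$. An *ideal connection* is a tuple $(t,\lambda,A,Z)$, where $A$ is a connection on $W_\lambda$ up to gauge and $Z$ is an effective $0$-cycle. Their total charge is the fixed one, increased by $\delta$ on the component of $x_0$ if $\lambda>0$. The *measure* $\mathfrak m$ of the tuple is the Chern–Weil form of $A$ plus $Z$, with an extra mass $\delta$ at $x_0$ if $\lambda=0$. Its *bad set* $\Sigma$ is the support of $Z$, together with $x_0$ if $\lambda=0$.

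A sequence converges if $t$ and $\lambda$ converge, the measures converge weakly, and the connections converge smoothly up to gauge on compact sets avoiding the bad set of the limit. If the limit has $\lambda=0$, the measures are first pushed forward to $W$. As in [D-K, §4.4], Uhlenbeck's compactness and removable singularity theorems make the ideal instantons a compact metrizable space. When $\lambda\to0$, the mass collected at $x_0$ is nonnegative and congruent to $\delta$ modulo $1$, as required.

The following estimates are uniform in $t$ and $\lambda$:
$$\|f\|_4\le C(\|df\|_2+\|f\|_2),\tag{2.1}$$
$$|2d_A^+d_A^*u-\nabla_A^*\nabla_Au|\le C(1+|F_A^+|)\,|u|\qquad(u\in\Omega^+(\mathfrak g)).\tag{2.2}$$
For (2.1), the metric is uniformly equivalent to $g_t$ on $|z|\ge\lambda$, and is a rescaling of a fixed metric on $|z|\le2\lambda$. One combines the two Sobolev inequalities using the scale-invariant extension operator from the annulus. For (2.2), the Weitzenböck formula involves only $F_A^+$, the scalar curvature and the self-dual Weyl curvature. The last two vanish on $|z|\le\sqrt\lambda$, since the Burns metric is scalar-flat Kähler. Elsewhere the metric is bounded in $C^2$.

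When $d_A^+$ is onto, write $G_A=(d_A^+d_A^*)^{-1}$ and $P_A=d_A^*G_A$.

**Lemma 2.3.** *Let $(t_n,\lambda_n,A_n,Z_n)\to(t,\lambda,A,Z)$, with $\sup|F^+_{A_n}|$ bounded and $d_A^+$ onto. Then for large $n$,*
$$\|u\|_4+\|\nabla_{A_n}u\|_2\le C\|d_{A_n}^*u\|_2\qquad(u\in\Omega^+(\mathfrak g)).$$
*If $\zeta_n$ is bounded in $L^2$ and tends to $\zeta$ in $L^2_{k,\rm loc}$ off $\Sigma$, then $G_{A_n}\zeta_n\to G_A\zeta$ in $L^2_{k+2,\rm loc}$ off $\Sigma$.*

*Proof.* By (2.1), (2.2) and Kato's inequality, the left side is at most $C(\|d^*_{A_n}u\|_2+\|u\|_2)$. If the estimate fails, there are $u_n$ with $\|u_n\|_2=1$ and $\|d_{A_n}^*u_n\|_2\to0$. They are bounded in $L^4$, so their $L^2$ mass cannot concentrate near $\Sigma$. A weak limit is therefore a nonzero $u\in L^2_1$ with $d_A^*u=0$ off $\Sigma$. Points have zero capacity, so this equation holds everywhere. This contradicts the surjectivity of $d_A^+$.

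In the second statement, $G_{A_n}\zeta_n$ is bounded in $L^2_1$. A weak limit solves $d_A^+d_A^*u=\zeta$ off $\Sigma$, hence everywhere, and so equals $G_A\zeta$. Interior elliptic estimates give the stated convergence. ∎

Next we introduce the equations. Fix the following data:

* a cycle $Z_0$ on $W$, and a union $D$ of open coordinate balls with disjoint closures which contains $x_0$ and $Z_0$; put $W^0=W-D$;
* a compact set $N\subset W-\overline D$ whose interior meets every component;
* a smooth path of connections $b_t$ on $W$, irreducible on each component of $W^0$;
* a smooth path of polynomial maps $\sigma_t$ from $\Omega^1(W^0,\mathfrak g)$ to self-dual forms supported in $N$, continuous from $L^2_k$ to $L^2_k$ for all $k\ge3$.

We assume that **(I)** $\sigma_t=0$, or that **(II)** $g_t$ is constant.

Let $T_t$ be the orthogonal complement of $d_{b_t}\Omega^0(W^0,\mathfrak g)$. This is the Coulomb slice with Neumann boundary condition. If $A|_{W^0}$ is near $b_t$ up to gauge, it has a unique representative $b_t+e$ with $e\in T_t$ small. This identifies the adjoint bundles over $W^0$, and we put $\mathfrak s_t(A)=\sigma_t(e)$. Let $K_A$ be the derivative at $A$ of the smooth gauge-equivariant map $\mathfrak s_t$. Consider the equation
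$$F_A^+=\mathfrak s_t(A).\tag{2.4}$$
Let $\mathcal S$ be the space of ideal solutions with $Z$ lying over $D$, the fixed charges being those of $(b_t,Z_0)$. Let $\mathcal S_t$ be its fibre over $t$.

The space $\mathcal S$ is locally compact. Indeed, near a given point, $e$ is bounded in $L^2_k$ and small balls centred on $\partial D$ have small energy. Uhlenbeck's regularity theorem and bootstrapping in (2.4) then bound all derivatives near $W^0$. Over $D$ the connections are instantons, and the compactness theorem applies.

Let $\mathcal S^\circ\subset\mathcal S$ be the set where $d_A^+$ is onto and $1-K_AP_A$ is injective. Since $K_AP_A$ is compact and its values are supported in $N$, the second condition can be tested on forms supported in $N$, and it implies invertibility.

The set $\mathcal S^\circ$ is open, and on forms supported in $N$ the $L^2_k$ operator norm of $(1-K_AP_A)^{-1}$ is locally bounded. To see this, note that on these forms $K_AP_A$ is locally uniformly bounded from $L^2_k$ to $L^2_{k+1}$, by Lemma 2.3. So if $\|\zeta_n\|_{L^2_k}=1$ and $(1-K_{A_n}P_{A_n})\zeta_n\to0$ along a convergent sequence, a subsequence of $\zeta_n$ converges to a nonzero element of the limiting kernel.

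Our standing assumption is that
$$(t,0,b_t,Z_0)\in\mathcal S^\circ\quad\text{for all }t.\tag{2.5}$$

The operator $(\xi,u)\mapsto d_{b_t}\xi+d_{b_t}^*u$ is elliptic. By unique continuation, forms supported in $N$ span its cokernel. Hence we can write
$$\dot b_t=h_t+d_{b_t}^*u_t+d_{b_t}\xi_t,$$
with $h_t$ supported in $N$ and smooth in $t$. Let $\Pi^+$ be the projection onto self-dual forms. At a point of $\mathcal S^\circ$ define
$$v=h_t+P_A\zeta,\qquad(1-K_AP_A)\zeta=\partial_t\mathfrak s_t(A)-(\partial_t\Pi^+)F_A-d_A^+h_t+K_Ah_t.\tag{2.6}$$
This is the unique $v$ in $h_t+\operatorname{im}P_A$ for which $\partial_t+v$ is tangent to the solutions of (2.4).

For fixed $(\lambda,Z)$, the points of $\mathcal S^\circ$ form a finite-dimensional manifold, on which $\partial_t+v$ is a smooth vector field. We call its integral curves *trajectories*. By the choice of $h_t$, the path (2.5) is a trajectory. By Lemma 2.3 and the preceding discussion, $v$ converges smoothly off the bad set along any convergent sequence in $\mathcal S^\circ$.

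Along a trajectory, for a smooth function $f$, we have
$$\frac d{dt}\int f\,d\mathfrak m=\text{const}\cdot\int df\wedge\operatorname{tr}(v\wedge F_A).\tag{2.7}$$
The next lemma bounds the right side independently of the scale of $f$.

**Lemma 2.8.** *Let $\mathcal C\subset\mathcal S^\circ$ be compact, and let $O$ be a coordinate ball with centre $x$. Consider points of $\mathcal C$ for which $O\subset W_\lambda$ and the metric on $O$ lies in a given $C^\infty$-compact family. Put $f_\varepsilon=\beta(|\cdot-x|/\varepsilon)$. Then*
$$\Bigl|\int df_\varepsilon\wedge\operatorname{tr}(v\wedge F_A)\Bigr|\le C,$$
*uniformly in these points and in small $\varepsilon$.*

*Proof.* The norms $\|F_A\|_2$ and $\|\zeta\|_2$ are bounded on $\mathcal C$. We claim that $\zeta$ is bounded in the Lorentz space $L^{2,1}$ near $x$. In case (II) it is even bounded pointwise.

In case (I), we have $|\zeta|\le C(1+|F_A|)$ and $A$ is an instanton. Combine the Weitzenböck formula for $F_A$ with the refined Kato inequality $|d|F_A||^2\le\frac23|\nabla_AF_A|^2$ of [Rad]. With $\Delta=d^*d$, this gives weakly
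$$\Delta|F_A|^{1/2}\le C(1+|F_A|)\,|F_A|^{1/2}.$$
The right side is bounded in $L^{4/3}$. The Green kernel lies in $L^{2,\infty}$, and $L^{2,\infty}*L^{4/3}\subset L^{4,4/3}$ by [ONe]. So $|F_A|^{1/2}$ is bounded in $L^{4,4/3}$ on a smaller ball. Thus $F_A$ is bounded there in $L^{2,2/3}\subset L^{2,1}$, which proves the claim.

Put $u=G_A\zeta$. It is bounded in $L^2$ by Lemma 2.3, and $\Delta|u|\le C(|u|+|\zeta|)$ by (2.2). Since $L^{2,\infty}$ pairs with $L^{2,1}$, the function $|u|$ is uniformly bounded near $x$. Testing $d_A^+d_A^*u=\zeta$ against $f_{2\varepsilon}^2u$ now gives
$$\int_{B_{2\varepsilon}}|\nabla_Au|^2\le C\int_{B_{4\varepsilon}}(\varepsilon^{-2}+|\zeta|)\le C\varepsilon^2.$$
Hence $\|v\|_{L^2(B_{2\varepsilon})}\le C\varepsilon$. As $|df_\varepsilon|\le C/\varepsilon$, the lemma follows. ∎

Where $\lambda>0$ and $Z=0$ there is a universal $PU(r)$-bundle. Let $\mu(E)$ be the slant product of its charge class with $[E]$. This is a rational class of degree two.

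**Proposition 2.9.** *Assume (2.5). Then the germ of $\mathcal S_0$ at $(b_0,Z_0)$ is homeomorphic to the germ of $\mathcal S_1$ at $(b_1,Z_0)$, by a map preserving $\lambda$, $Z$ and $\mu(E)$. If the data depend smoothly on $s\in S^1$, the same holds over $S^1$ for germs along the two loops.*

*Proof.* Fix a compact set $\mathcal C\subset\mathcal S^\circ$.

First let $\gamma$ be a trajectory in $\mathcal C$, defined for $t<T$. Let $p$ be a limit point as $t\to T$. By (2.7) and Lemma 2.8, letting $\varepsilon\to0$, the multiplicities of a point $x$ in the cycles of $p$ and $\gamma(t)$ differ by at most $C(T-t)$. So $p$ has the same cycle as $\gamma$, and no curvature concentrates. Therefore $\gamma$ stays in a compact part of its manifold and extends to $T$.

Next let $\gamma_n:[0,T_n]\to\mathcal C$ be trajectories with $T_n\to T$ and $\gamma_n(0)\to p=(0,\lambda,A,Z)$. We show that they converge uniformly to the trajectory through $p$.

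Take a point $x$, different from $x_0$ if $\lambda=0$. By Lemma 2.8, the multiplicities of $x$ in limits of $\gamma_n(t_n)$ and $\gamma_n(t_n')$ along a common subsequence differ by at most $C\limsup|t_n-t_n'|$. These multiplicities are integers. Subdividing the time interval, we see that they all equal the multiplicity of $x$ in $Z$. So all limit points have the same bad set $\Sigma$.

By compactness of $\mathcal C$, all covariant derivatives of $v$ along the $\gamma_n$ are therefore uniformly bounded on compact sets off $\Sigma$. Choose gauges in which $\dot A_n=v$ and $A_n(0)\to A$ off $\Sigma$. Integrating in $t$ bounds $A_n(t)$ locally in $C^j$, by induction on $j$. A subsequence thus converges off $\Sigma$ to a path $A(t)$ with $\dot A=v$. The multiplicity at $x_0$ is determined by the total charge. Hence this subsequence of $\gamma_n$ converges uniformly to a continuous path $\gamma$ in $\mathcal C$.

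Suppose $\lambda=0$. For small $\varepsilon$ and $f_\varepsilon$ centred at $x_0$, the form $df_\varepsilon$ is supported off $\Sigma$. So (2.7) passes to the limit. Lemma 2.8, applied to the points $\gamma(t)$ on $W_0$, shows that the multiplicity at $x_0$ is Lipschitz in $t$. It is therefore constant as well.

In all cases $\gamma$ now has constant cycle, so it lies in a compact part of one of our finite-dimensional manifolds. The bounds on $v$ along $\gamma$ then hold on the whole four-manifold. The same integration shows that $A(t)$ extends smoothly across $\Sigma$. Thus $\gamma$ is the trajectory through $p$, and by uniqueness the whole sequence converges.

Now take $\mathcal C$ to be a neighbourhood of the path (2.5). The two statements just proved show that trajectories starting near $(b_0,Z_0)$ exist until $t=1$ and depend continuously on the initial point. Reversing time gives the inverse map. The flow fixes $\lambda$ and $Z$, and it preserves $\mu(E)$ because it is an isotopy. An extra parameter $s$ is left fixed by the flow and changes nothing in the proof. ∎

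## 3. Excision

We now compare the blowups of two different four-manifolds. The plan is to exchange small balls between them and to deform the resulting equation by Proposition 2.9.

For $(X,g,x_0)$ as in the introduction, let $\mathfrak X$ be the space of ideal instantons with $0\le\lambda\le\lambda_0$. Its fibre over $0$ is $\overline M_\kappa(X)$, and its other fibres are the spaces $\overline M_{\kappa+\delta}(\widetilde X)$. Define $\mathfrak X'$ in the same way for a second manifold $(X',g',x_0')$, with its own line bundle and the same $r$ and $a$. Charges are omitted when the base points determine them.

**Proposition 3.1.** *Let $A$ and $A'$ be good instantons on $X$ and $X'$. Take distinct points $x_0,\dots,x_l\in X$ and distinct points $x'_0,\dots,x'_l\in X'$. Put $Z=\sum m_ix_i$ and $Z'=\sum m_ix_i'$ with $m_i\ge0$. Let $Y$ be an effective cycle on $X$ avoiding the $x_i$. Then there is a homeomorphism of germs*
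$$\Bigl(\mathfrak X\times M(X'),\ ((A,Y+Z),A')\Bigr)\cong\Bigl(\overline M(X)\times\mathfrak X',\ ((A,Y),(A',Z'))\Bigr).$$
*It preserves $\lambda$ and $\mu(E)$. It fixes the part of the cycle near $Y$, and moves the rest by identifying coordinates at $x_i$ and $x_i'$. If $A$ runs through a smooth loop of good instantons, the same holds over $S^1$ for germs along the loops.*

*Proof.* Put $W=X\sqcup X'$ and $b_0=(A,A')$. Use oriented normal coordinates at $x_i$ and $x_i'$ for $i\ge1$.

We begin with an estimate. If $D$ is a union of sufficiently small balls with fixed centres, then
$$\|\xi\|_{L^4(W-D)}\le C\|d_{b_0}\xi\|_{L^2(W-D)}\qquad(\xi\in\Omega^0(W-D,\mathfrak g)),\tag{3.2}$$
with $C$ independent of the radii. To prove it, extend $\xi$ over each ball so that its Dirichlet norm there is bounded by that on the surrounding annulus. Apply the corresponding inequality on $W$, which holds by irreducibility. The terms containing the connection matrix are absorbed, since its $L^4$ norm on the balls is small. For the same reason, (3.2) survives $L^4$-small changes of $b_0$.

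*Step 1: flattening the metric.* Near the $x_i$ and $x_i'$ put $g_t=g+t\beta(|z|/\varepsilon)(g_{\rm eu}-g)$. This path is $C^0$-small for small $\varepsilon$. The implicit function theorem in $L^4_1$ gives a smooth path of good $g_t$-instantons near $b_0$. Apply case (I) of Proposition 2.9 to this path twice: once with the blowup at $x_0$ and the cycle $Y+Z$, and once with the blowup at $x_0'$ and the cycle $Y+Z'$. We may therefore assume that the metrics are Euclidean near all the $x_i$ and $x_i'$.

*Step 2: exchanging the balls.* Take a new small $\varepsilon$, and identify the balls of radius $\varepsilon$ about $x_i$ and $x_i'$. Trivialize the bundles there in radial gauge for $b_0$. Let $D$ be the union of the balls of radius $\varepsilon^2$ about the $x_i$ and the points of $Y$. Define $D'$ in the same way, with $x_i'$ in place of $x_i$.

Choose a function $\theta$ equal to $\pi/2$ for $|z|\le2\varepsilon^2$ and to $0$ near $|z|=\varepsilon$, with $|d\theta|\le C/(|z|\,|\log\varepsilon|)$. Then $\|d\theta\|_4\to0$ as $\varepsilon\to0$.

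On the shells $\varepsilon^2\le|z|\le\varepsilon$, a form on $W$ is a pair $\alpha=(\alpha_1,\alpha_2)$, with $\alpha_1$ on $X$ and $\alpha_2$ on $X'$. Put
$$R\alpha=(\cos\theta\,\alpha_1-\sin\theta\,\alpha_2,\ \sin\theta\,\alpha_1+\cos\theta\,\alpha_2).$$
Extend $R$ by the identity outside the large balls, and let it send a form on the small ball about $x_i'$ to its negative on the small ball about $x_i$. Then $R$ is an isometry from forms on $W-D$ to forms on $W-D'$.

Consider ideal connections with cycle over $D$, whose bundle is identified with that of $b_0$ outside $D$. Define $\Phi$ on these as follows. Apply $R$ to the connection matrices outside $D$. Move the contents of the small ball about $x_i$, that is, the bundle, connection, cycle and blowup, to the small ball about $x_i'$. The pieces match because $\theta=\pi/2$ near these balls. So $\Phi$ is a bijection onto the analogous set for $D'$.

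Write $J(\alpha_1,\alpha_2)=(-\alpha_2,\alpha_1)$. If $B$ is a connection with matrices $\alpha$, then outside $D$
$$R^{-1}F^+_{\Phi(B)}=F_B^++Q(B),\qquad Q(B)=\bigl(d\theta\wedge J\alpha+R^{-1}(R\alpha\wedge R\alpha)-\alpha\wedge\alpha\bigr)^+,\tag{3.3}$$
where products of pairs are taken componentwise. The form $Q(B)$ vanishes outside the large balls. Its component on $X$ also vanishes for $|z|\le2\varepsilon^2$, and we extend it by zero over $D$. Thus $\Phi(B)$ is an instanton exactly when $F_B^++Q(B)=0$.

*Step 3: the path of equations.* Put $b_1=\Phi^{-1}(b_0)$. On $|z|\le2\varepsilon^2$ in $X$, its matrix is that of $A'$. We join $b_0$ to $b_1$ as follows. On $|z|\le\frac32\varepsilon^2$ in $X$, pass smoothly from $A$ to the trivial connection and on to $A'$, by pulling back under the dilations $z\mapsto\tau z$, $0\le\tau\le1$. Elsewhere use the straight line, patching the two paths by a cut-off on $\frac32\varepsilon^2\le|z|\le2\varepsilon^2$.

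The resulting $b_t$ is anti-self-dual near $\overline D$ and equals $b_0$ outside the large balls. Inside them, $|b_t|\le C|z|$ and $|\nabla b_t|\le C$. Hence $\|b_t-b_0\|_4$ and $\|F_{b_t}^+\|_2$ tend to zero with $\varepsilon$. Define
$$\sigma_t(e)=F_{b_t}^+-t\bigl(Q(b_t+e)-Q(b_t)\bigr).$$
Its values are supported in the complement $N$ of the balls of radius $\frac32\varepsilon^2$ concentric with those of $D$. Then $b_t$ solves (2.4). This equation is $F_B^+=0$ at $t=0$, and $F_B^++Q(B)=0$ on the slice at $t=1$.

We check (2.5). The inequality $\|u\|_4\le C\|d_{b_t}^*u\|_2$ holds at $t=0$, and so holds uniformly in $t$ for small $\varepsilon$. Therefore $P_{b_t}:L^{4/3}\to L^2$ is uniformly bounded. For a $1$-form $v$, let $d_{b_t}\xi$ be the orthogonal projection of $v|_{W-D}$ to the gauge directions. Then
$$K_{b_t}v=-t\,(dQ)_{b_t}(v-d_{b_t}\xi)+[F_{b_t}^+,\xi].$$
The coefficients of $(dQ)_{b_t}$ are small in $L^4$, and $\|\xi\|_4\le C\|v\|_2$ by (3.2). So the norm of $K_{b_t}:L^2\to L^{4/3}$ tends to zero with $\varepsilon$, and $1-K_{b_t}P_{b_t}$ is injective. Case (II) of Proposition 2.9 now identifies the germ of $\mathcal S_0$, which is that of $\mathfrak X\times M(X')$, with the germ of $\mathcal S_1$.

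*Step 4: the end of the path.* By (3.3), $\Phi$ identifies $\mathcal S_1$ with the ideal instantons whose restrictions to $W-D'$ lie near $b_0$ in $b_0+RT_1$. It remains to show that $b_0+RT_1$ is a slice for the gauge group of $W-D'$.

The operator $R^{-1}d_{b_0}R-d_{b_1}$ has order zero, vanishes near the boundary, and has $L^4$-small coefficients. By (3.2), the form
$$(\xi,\xi')\mapsto\langle R^{-1}d_{b_0}R\xi,\ d_{b_1}\xi'\rangle$$
is coercive. The Lax–Milgram theorem and regularity for the Neumann problem show that $RT_1$ is a complement to $\operatorname{im}d_{b_0}$ in every $L^2_k$. Since $b_0$ is irreducible on each component of $W-D'$, the slice theorem applies. The remaining central gauge transformations extend over $D'$ and act trivially. This identifies $\mathcal S_1$ with $\overline M(X)\times\mathfrak X'$ near the base point. The bundle over $E$ is not altered by $\Phi$, so $\mu(E)$ is preserved.

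Finally, a loop of instantons lives on a bundle over $S^1\times X$. As $SU(r)$ is connected, we can frame this bundle along each $S^1\times\{x_i\}$. All the choices above can then be made smoothly in the loop parameter. ∎

## 4. The projective plane

This section identifies $\mathfrak X'$ in algebraic terms for $X'=\mathbb P^2$ and $c=H$, the hyperplane class. Choose a Kähler metric in the class $H$ which is Euclidean in holomorphic coordinates near $x_0'$. Then $g'_\lambda$ is Kähler, with class $H-\epsilon E$, where $\epsilon\to0$ as $\lambda\to0$.

We recall the following known facts. The charge is bounded and $\lambda$ is small.

**(4.1)** On the blowup, slope stability for $g'_\lambda$ is the same as stability for $H$. On both surfaces semistable sheaves are stable. The Gieseker spaces $\mathfrak M$ and $\widetilde{\mathfrak M}$ are smooth and projective of the expected dimension, and are nonempty for large charge [H-L]. Bundles are dense in them [Bar, Theorem 2.3]. Instantons correspond to stable bundles [D-K, U-Y], and they are good because the canonical class has negative degree.

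**(4.2)** There is a birational morphism $\rho:\widetilde{\mathfrak M}\to\widetilde U$ onto a normal projective variety, whose fibres are the sets of sheaves $\mathcal E$ with given $\mathcal E^{\vee\vee}$ and given cycle of $\mathcal E^{\vee\vee}/\mathcal E$. For large $n$, an ample $\mathbb Q$-class on $\widetilde U$ restricts to $\mu(nH-E)$ on the locus of bundles [LiJ], [H-L, §8.2]. Over each stratum, $\rho$ is a fibre bundle whose fibre is a product of punctual Quot schemes. These are irreducible [Bar, §2] and have no odd cohomology [N-Y, §3]. There is a similar morphism $\mathfrak M\to U$.

**(4.3)** Blowing up multiplies the Poincaré series of the Gieseker spaces by $\Theta_a(y,q)/\prod_n(1-y^{2rn}q^n)^r$. It multiplies the series of Euler characteristics of the spaces of stable bundles by $\Theta_a(1,q)$. See [Yos] and [Got, Proposition 3.1].

The intersection complex of $\widetilde U$ is a summand of $R\rho_*\mathbb Q$. By (4.2), its cohomology sheaves are locally constant along the strata and vanish in odd degrees. In particular it is the complex $IC$ of the introduction. The same holds for $U$.

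The next lemma extends the comparison theorem of J. Li [LiJ] and Morgan [Mor] to the degenerating metrics; compare [Buc].

**Lemma 4.4.** *The natural bijection $U\to\overline M(\mathbb P^2)$ is a homeomorphism. There is a continuous map $\Gamma:\widetilde U\times[0,\lambda_0]\to\mathfrak X'$ over $[0,\lambda_0]$, which is a stratum-preserving homeomorphism over $(0,\lambda_0]$ and a projective morphism $\pi:\widetilde U\to U$ over $0$.*

*Proof.* We first define $\Gamma$ on $\widetilde{\mathfrak M}\times[0,\lambda_0]$. For $\lambda>0$, take the instanton on $\mathcal E^{\vee\vee}$ and the cycle of $\mathcal E^{\vee\vee}/\mathcal E$. For $\lambda=0$, take the instanton on the reflexive hull of the direct image of $\mathcal E$, which is stable. Keep the cycle away from $E$, and put the remaining charge at $x_0'$.

To prove continuity, let $(\mathcal E_n,\lambda_n)\to(\mathcal E,\lambda)$. By density and compactness, we may assume that $\mathcal E_n$ is locally free, that $\lambda_n>0$, and that $\Gamma(\mathcal E_n,\lambda_n)$ converges to some $(A,Z)$. We must identify $(A,Z)$. We work on the blowup if $\lambda>0$, and on $\mathbb P^2$ if $\lambda=0$. Let $\Omega$ be the complement of the bad set of $(A,Z)$ and of the singularities of $\mathcal E$. It omits finitely many points.

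Over $\Omega$, give $\mathcal E_n$ two metrics with the same fixed determinant. The first comes from the universal family, and for it $\mathcal E_n$ converges to $\mathcal E$. The second is the instanton metric, and for it $\mathcal E_n$ converges to the holomorphic bundle $\mathcal E_A$. Let $\iota_n$ be the identity map from the first to the second, scaled to have supremum norm one on a fixed closed ball $O\subset\Omega$.

Every point of $\Omega$ lies on a smooth complete curve in $\Omega$ which meets the interior of $O$. On such a curve the curvatures are bounded, so $\Delta\log|\iota_n|\le C$. Hence the supremum of $\log|\iota_n|$ on the curve exceeds its mean by a bounded amount. Since $\log|\iota_n|\le0$ on $O$, that supremum is bounded. Moving the curve, we find that $\iota_n$ is locally bounded on $\Omega$.

A subsequence therefore converges to a nonzero holomorphic map $\mathcal E|_\Omega\to\mathcal E_A|_\Omega$. It extends to the reflexive hulls by Hartogs' theorem, and is an isomorphism there by stability. This identifies $A$.

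Let $x$ be an omitted point, different from $x_0'$ if $\lambda=0$. The $\iota_n$ converge to an isomorphism on a small sphere about $x$. So the two limits induce homotopic trivializations of $\mathcal E_n$ on this sphere. The resulting relative second Chern number equals the multiplicity of $x$ in $Z$, by Chern–Weil theory. It also equals the length of $\mathcal E^{\vee\vee}/\mathcal E$ at $x$, by flatness. The total charge then fixes the multiplicity at $x_0'$. This proves continuity.

The map descends to $\widetilde U\times[0,\lambda_0]$. Over $(0,\lambda_0]$ it is proper and bijective, hence a homeomorphism. The same argument without the blowup applies to $U$. Finally, the graph of $\pi$ is closed and constructible, and maps bijectively to the normal variety $\widetilde U$. So $\pi$ is a morphism by Zariski's main theorem. ∎

**Lemma 4.5.** *The formulae of Theorems 1.3 and 1.4 hold for $\mathbb P^2$ with $c=H$ and this metric.*

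*Proof.* By Lemma 4.4 we may use the algebraic spaces. Blowing up increases $b_2$ and $\chi$ by one. The first formula follows from (4.3) and Baranovsky's formula (1.6). The second follows from (4.3) and $\sum_n\chi(\operatorname{Sym}^nX)q^n=(1-q)^{-\chi(X)}$. ∎

## 5. The universal functions

We return to an arbitrary $(X,g)$, fix $\kappa$, and assume that the instantons of charge at most $\kappa$ are good. We shall express the cohomology on the blowup through nearby cycles on $\overline M_\kappa(X)$, and show that these have a universal form. Lemma 4.5 then determines the universal functions.

For small $\lambda_0$, all instantons occurring in $\mathfrak X$ are good. Surjectivity of $d_A^+$ follows from Lemma 2.3 and compactness. Irreducibility holds because a parallel section of unit length would pass to the limit.

Apply Proposition 3.1 with $X'=\mathbb P^2$ and $Y=0$. It shows that every point of $\overline M_\kappa(X)$ has a neighbourhood in $\mathfrak X$ whose product with a ball is homeomorphic to an open set in $\mathbb R^d\times\mathfrak X'$. The homeomorphism preserves $\lambda$ and the strata. We call these neighbourhoods *charts*. Shrinking $\lambda_0$ and restricting to $\lambda<\lambda_0$, we may assume that they cover $\mathfrak X$. Deligne's construction and the sheaf operations below are local and commute with taking the product with a ball. So they can be examined in charts.

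Let $i:\overline M_\kappa(X)\to\mathfrak X$ be the inclusion, and let $j:\mathfrak X^+\to\mathfrak X$ be its open complement. For $\mathcal F=\mathbb Q$ or $IC$ on $\mathfrak X^+$, put
$$\psi\mathcal F=i^*Rj_*\mathcal F.$$
For $\mathbb P^2$, Lemma 4.4 and proper base change give $\psi\mathcal F=R\pi_*\mathcal F$.

**Lemma 5.1.** *The complexes $\mathbb Q$, $IC$ and $\psi\mathcal F$ on $\overline M_\kappa(X)$ have finite-dimensional cohomology. For $0<\lambda<\lambda_0$,*
$$H^*(\overline M_{\kappa+\delta}(\widetilde X),\mathcal F)\cong H^*(\overline M_\kappa(X),\psi\mathcal F).$$

*Proof.* In charts these complexes are pulled back from algebraically constructible ones. So every neighbourhood of a point contains a smaller one to which restriction has finite rank in cohomology. On a compact space this implies finiteness, by Wilder's Mayer–Vietoris argument [Bor, V.3].

Let $p:\mathfrak X\to[0,\lambda_0)$ be the projection, which is proper. In charts, $(\mathfrak X^+,\mathcal F)$ is locally a product in the $\lambda$ direction. Hence $\mathcal F$ restricts to the corresponding complex on each fibre. Also the local cohomology of $\mathcal F$ with supports in $\{\lambda\ge\lambda_1\}$, or in $\{\lambda\le\lambda_1\}$, vanishes along $\lambda=\lambda_1$. By [K-S, 2.7.2], the direct image of $\mathcal F$ has constant cohomology sheaves on $(0,\lambda_0)$. By proper base change, both sides of the formula equal the stalk of $Rp_*Rj_*\mathcal F$ at $0$. ∎

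**Lemma 5.2.** *The class $-\mu(E)$ extends uniquely to a class $\eta\in H^2(\mathfrak X^+,\mathbb Q)$. In the charts, $\eta$ is pulled back from an ample class on $\widetilde U$.*

*Proof.* Let $\iota$ be the inclusion of the locus $Z=0$ in $\mathfrak X^+$. The other strata have codimension at least four, so $\tau_{\le1}R\iota_*\mathbb Q=\tau_{\le1}IC$. In charts this is $\mathbb Q$, by (4.2). Thus for every open set $O$ there is an exact sequence
$$0\to H^2(O)\to H^2(\iota^{-1}O)\to H^0(O,R^2\iota_*\mathbb Q).$$
So an extension is unique, and its existence is a local question.

By Proposition 3.1, $\mu(E)$ corresponds in a chart to $\mu(E)$ for $\mathbb P^2$. Choose a line avoiding the small balls about the $x_i'$. Over this line the slice identifies all bundles in the chart with a fixed one. So $\mu(H)=0$ in the chart, and $-\mu(E)=\mu(nH-E)$ there. This class extends to an ample class by (4.2). ∎

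For $m\ge0$, regard $\overline M_{\kappa-m}(X)$ as the closed subset of $\overline M_\kappa(X)$ where the cycle contains $mx_0$. Put $S^m=\overline M_{\kappa-m}(X)-\overline M_{\kappa-m-1}(X)$.

For each $m$, fix once and for all an instanton $A'_m$ on $\mathbb P^2$. Choose it general, so that both complexes $R\pi_*\mathcal F$ have locally constant cohomology along $M(\mathbb P^2)\times\{mx_0'\}$ near $A_m'$. Apply Proposition 3.1 with $l=0$ at a point $(A,Y+mx_0)$ of $S^m$. By the Künneth formula, it gives a local isomorphism
$$\psi\mathcal F\boxtimes\mathbb Q\cong\mathcal F\boxtimes R\pi_*\mathcal F.\tag{5.3}$$
The right side lives on $\overline M(X)\times\overline M(\mathbb P^2)$, near $((A,Y),(A'_m,mx_0'))$.

The following theorem implies Theorem 1.3.

**Theorem 5.4.** *There are finite-dimensional graded vector spaces $V_m$, depending only on $r$, $a$ and $m$, such that*
$$IH^*(\overline M_{\kappa+\delta}(\widetilde X))\cong\bigoplus_{m\ge0}V_m\otimes IH^*(\overline M_{\kappa-m}(X)).$$
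*Their Poincaré polynomials satisfy*
$$\sum_{m\ge0}P(V_m;y)\,q^{m+\delta}=\frac{\Theta_a(y,q)}{\prod_{n\ge1}(1-y^{2rn}q^n)^{r-1}}.$$

*Proof.* Refine the stratification of $\overline M_\kappa(X)$ by recording the multiplicity at $x_0$. All codimensions remain even. By (5.3), the cohomology sheaves of $\psi IC$ are locally constant along the refined strata.

First take $X=\mathbb P^2$. By the decomposition theorem [BBD, 6.2.5], $\psi IC=R\pi_*IC$ is a sum of shifted intersection complexes of local systems on refined strata. No summand belongs to a stratum with $Y\ne0$. Indeed, the perverse cohomology sheaves of the right side of (5.3) are intermediate extensions from $M(X)\times\overline M(\mathbb P^2)$, and so have no summand supported on such a stratum. Hence only the strata $M_{\kappa-m}(X)\times\{mx_0\}$ occur.

Now let $X$ be arbitrary. Give $\overline M_\kappa(X)$ the perverse $t$-structure which assigns to each refined stratum half its codimension [BBD, §2.1]. This needs no algebraic structure. In charts, ${}^pH^k(\psi IC)$ is the pullback of the corresponding object for $\mathbb P^2$. So it is locally a sum of intersection complexes on the sets $\overline M_{\kappa-m}(X)$. There are no nonzero maps between summands with different $m$, so the local decompositions glue. We obtain
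$${}^pH^k(\psi IC)=\bigoplus_mIC\bigl(\overline M_{\kappa-m}(X),\mathcal L^k_m\bigr)[-2rm]$$
for local systems $\mathcal L_m^k$ on $M_{\kappa-m}(X)$.

The class $\eta$ of Lemma 5.2 gives a global morphism $\psi IC\to\psi IC[2]$. Put $e=2r\delta=\dim_{\mathbb C}\widetilde U-\dim_{\mathbb C}U$. The relative hard Lefschetz theorem [BBD, 6.2.10], applied in charts, shows that
$$\eta^k:{}^pH^{e-k}(\psi IC)\to{}^pH^{e+k}(\psi IC)$$
is an isomorphism for every $k\ge0$. Deligne's splitting criterion [Del], which holds for any $t$-structure, now gives
$$\psi IC\cong\bigoplus_k{}^pH^k(\psi IC)[-k].$$

Take a smooth loop in $M_{\kappa-m}(X)$. The loop version of Proposition 3.1 identifies the pullback of $\mathcal L^k_m$ to this loop with the pullback of the corresponding system for $\mathbb P^2$ to the constant loop at $A_m'$. So $\mathcal L^k_m$ is constant, and its rank is independent of $X$ and $\kappa$. Let $V_m$ be the sum of these stalks, placed in degrees $k+2rm$. Lemma 5.1 gives the stated isomorphism.

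The blowup factor is therefore $\sum_mP(V_m;y)q^{m+\delta}$ for every $X$. The generating series for $\mathbb P^2$ is nonzero, so Lemma 4.5 determines this factor. ∎

**Theorem 5.5.** *The Euler characteristics of the Uhlenbeck spaces have the universal blowup factor $\Theta_a(1,q)/(1-q)$.*

*Proof.* By (5.3), the cohomology sheaves of $\psi\mathbb Q$ are locally constant on $S^m$. Their stalks are the cohomology groups of $\pi^{-1}(A_m',mx_0')$. Let $e_m$ be the Euler characteristic of this variety. It depends only on $r$, $a$ and $m$.

The loop argument above shows that these sheaves are constant on $M_{\kappa-m}(X)\subset S^m$. This open set is dense in $S^m$, and its complement does not locally disconnect $S^m$, because $U$ is normal. So the sheaves are constant on $S^m$. Lemma 5.1 and additivity give
$$\chi(\overline M_{\kappa+\delta}(\widetilde X))=\sum_{m\ge0}e_m\Bigl(\chi(\overline M_{\kappa-m}(X))-\chi(\overline M_{\kappa-m-1}(X))\Bigr).$$
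Thus the blowup factor is $(1-q)\sum_me_mq^{m+\delta}$ for every $X$, and Lemma 4.5 identifies it. This proves Theorem 1.4. ∎

*Remark 5.6.* Reducible instantons cannot be allowed. Take $X=\mathbb P^2$ with the metric of section four, and let $r=2$, $c=0$ and $a=1$. Then $\overline M_0(X)$ is a point, so Theorem 1.4 would give $\chi(\overline M_{1/4}(\widetilde X))=2$. But this space is empty. An irreducible instanton in it would be unobstructed with expected dimension $-4$. A reducible one would give an integral class of square $-1$ orthogonal to the Kähler class, whereas the only classes of square $-1$ are $\pm E$.

Irreducibility thus plays the role of the condition that $(H\cdot c_1)$ be odd in [L-Q2]. Our proof also uses the surjectivity of $d_A^+$, which the algebraic formulae for virtual Hodge polynomials do not need. In the setting of Corollary 1.5 it holds for generic metrics. For $r>2$ we keep it as a hypothesis.
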